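\documentclass[10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Space-time fluctuations of the Aztec diamond and of GUE minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grow a random tiling of the Aztec diamond by domino shuffling. At each time the height fluctuations are close to a Gaussian free field. We show that this field does not move: the diamonds of sizes $N$ and $tN$ carry asymptotically the same realisation of it.

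For the interlacing Brownian motions whose law at a fixed time is that of the eigenvalues of GUE minors, we prove more. We find the limiting moments of the height at arbitrary points of space-time, which is the Brownian case of a conjecture of Borodin and Ferrari. We also show that the dynamic exponent of this model is $2$.
\end{abstract}
\maketitle

\section{Introduction}
Johansson and Nordenstam \cite{JN} showed that the eigenvalues of the minors of a GUE matrix describe a random tiling of the Aztec diamond near the points where the disordered region meets the boundary. Both objects are snapshots of a growing random surface. The tiling is generated by the shuffling algorithm \cite{EKLP}, the eigenvalues by Warren's interlacing Brownian motions \cite{Wa}, and the second process is a limit of the first \cite{No}. These are basic examples of anisotropic KPZ growth in $2+1$ dimensions.

At a fixed time the surfaces are well understood, since they are determinantal. Borodin and Ferrari \cite{BF} studied a closely related dynamics on lozenge tilings and found that the determinantal structure extends to so called space-like families of points. For such families they proved convergence to a single Gaussian free field, composed with a map that is constant along the characteristics of the growth. They conjectured that the restriction to space-like families is unnecessary \cite[Conjecture 1.4]{BF}. The characteristics themselves are time-like, so the conjecture concerns points that the determinantal formulas do not reach. In this article we treat such points in the two models above.

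\subsection{Aztec diamond}
For $v\in\Z^2$ put $|v|=|v_1|+|v_2|$. Call $v$ a \emph{site at time $t$} if $|v|\le t$ and $t-|v|$ is even. We define heights $\h_t(v)$ on these sites recursively. If $|v|=t$, then $\h_t(v)=|v_1|-|v_2|$. Otherwise we require
\[
\h_t(v)-\h_{t-1}(v')\in
\begin{cases}\{1,-3\}&\text{for both horizontal neighbours $v'$ of $v$,}\\
\{-1,3\}&\text{for both vertical neighbours $v'$ of $v$.}\end{cases}
\]
This leaves one or two values, and in the second case an independent fair coin decides. The edges $vv'$ with difference $\pm3$ are the midlines of a domino tiling of the Aztec diamond of size $t-1$. The recursion is the shuffling algorithm, and by \cite{EKLP} the tiling is uniformly distributed for every $t$.

For a continuous function $g$ on $\mathbb R^2$, let
\[
\Phi_t(g)=\frac1{t^2}\sum_v g(v/t)\,\bigl(\h_t(v)-\E\h_t(v)\bigr).
\]
As $t\to\infty$ this converges in law to $\Phi(g)$, where $\Phi$ is a Gaussian free field on the arctic disc, see \cite{CJY,BG}.

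\begin{thm}\label{thm:aztec}
For every continuous $g$ and every $\tau>0$,
\[
\lim_{N\to\infty}\E\Bigl[\bigl(\Phi_{\lfloor\tau N\rfloor}(g)-\Phi_N(g)\bigr)^2\Bigr]=0 .
\]
Consequently $\bigl(\Phi_{\lfloor\tau_jN\rfloor}(g_j)\bigr)_{j\le p}$ converges in law to $\bigl(\Phi(g_j)\bigr)_{j\le p}$, with the same field $\Phi$ for all the times $\tau_j$.
\end{thm}

Thus the order $N^3$ coins tossed between the sizes $N$ and $2N$ have no effect on the macroscopic fluctuations. The proof is in section~\ref{sec:aztec}.

\subsection{Eigenvalues of GUE minors}
Let $B^n_i$, $1\le i\le n$, be independent Brownian motions with variance $1/N$ per unit time. Let $X^n_i$ start at $0$, follow $B^n_i$, and be reflected off $X^{n-1}_{i-1}$ from below and off $X^{n-1}_i$ from above, whenever these exist. Let $H(t)$ be Hermitian Brownian motion with $\E|H_{ab}(t)|^2=t/N$, and $H_n(t)$ its $n\times n$ main minor. Warren \cite{Wa} proved two facts. For fixed $t$, the array $X(t)$ has the law of the eigenvalues of all the $H_n(t)$. For fixed $n$, the process $X^n$ has the law of the eigenvalue process of $H_n$.

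For a point $\kappa=(x,n,t)$ put $\nu=n/N$ and
\[
h(\kappa)=\#\{i:X^n_i(t)>x\},\qquad
\Omega(\kappa)=\frac{x+i\sqrt{4\nu t-x^2}}{2t}.
\]
We always assume that $(x,\nu,t)$ lies in a fixed compact subset $\mathcal K$ of $\{t>0,\ x^2<4\nu t\}$. The characteristics are the rays through the origin, on which $\Omega$ is constant. Write
\[
\G(\Omega,\Omega')=\frac1{2\pi^2}\log\left|\frac{\Omega-\overline{\Omega'}}{\Omega-\Omega'}\right| .
\]

\begin{thm}\label{thm:moments}
Suppose that $\Omega(\kappa_j)\to\Omega_j$ as $N\to\infty$, where $\Omega_1,\dots,\Omega_p$ are distinct. Then
\[
\E\prod_{j=1}^p\bigl(h(\kappa_j)-\E h(\kappa_j)\bigr)\longrightarrow
\sum_{\text{pairings of }\{1,\dots,p\}}\ \prod_{\text{pairs }\{j,k\}}\G(\Omega_j,\Omega_k).
\]
\end{thm}

No ordering of the times or levels is assumed. The next theorem describes what happens when two points lie on nearly the same characteristic.

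\begin{thm}\label{thm:exponent}
For every $\varepsilon>0$ there is a $c>0$ such that the following holds for large $N$. To each $\kappa=(x,n,t)$ there is a set $E$ of times, with $|E\cap[t-\tau,t]|\le N^{-c}\tau$ for all $\tau>0$, such that
\[
\left|\Cov\bigl(h(\kappa),h(\kappa')\bigr)-\frac1{2\pi^2}\log\frac1\delta\right|\le\varepsilon\log N,
\qquad
\delta=\max\Bigl(|\Omega(\kappa)-\Omega(\kappa')|,\ \sqrt{\tfrac{t-s}N},\ \tfrac1N\Bigr),
\]
for all $\kappa'=(x',n',s)$ with $s\le t$ and $s\notin E$.
\end{thm}

In microscopic units, a time lag $T$ erases the fluctuations on distances below $T^{1/2}$ and keeps those above. In particular, for most $s$ the heights at two macroscopically distant points of one characteristic have correlation close to $1/2$. To leading logarithmic order this is the covariance of the additive stochastic heat equation, as Wolf \cite{Wo} predicted for anisotropic growth. Theorems~\ref{thm:moments} and~\ref{thm:exponent} are proved in section~\ref{sec:gue}.

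\subsection{Earlier work}
The free field for GUE minors at a fixed time is due to Borodin \cite{Bo}. Stationary states and logarithmic upper bounds on the growth of the variance were obtained by Toninelli \cite{To}, and for shuffling by Chhita and Toninelli \cite{CT}. Space-time covariances along characteristics were computed in \cite{BCT,BCF} after a limit that makes the dynamics linear and Gaussian. For the anisotropic KPZ equation, logarithmic corrections to diffusive scaling were found in \cite{CET}. Theorem~\ref{thm:exponent} is not precise enough to see such corrections. We know of no earlier proof of the statements above. We do not treat the particular lozenge dynamics of \cite{BF}, and for the Aztec diamond we obtain neither a rate nor pointwise moments.

The proof of theorem~\ref{thm:aztec} follows the scheme of the Boltzmann--Gibbs principle \cite{KL}. It uses the wave equation for creation rates from \cite{CEP}, and the splitting of dimer fluctuations into a free field and a white noise is due to Boutillier \cite{Bou}. In section~\ref{sec:gue} a covariance is expressed through a backward characteristic, in analogy with the second class particle in one dimension \cite{FFo}. The main new ingredients are propositions~\ref{prop:var} and~\ref{prop:sum} and lemma~\ref{lem:box}. The proofs of all the lemmas are collected in section~\ref{sec:lemmas}.

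\section{Aztec Diamond}\label{sec:aztec}
Write $\bar\h_t=\h_t-\E\h_t$, extended by zero to points that are not sites. The sequence $(\h_t)$ is a Markov chain. Given $\h_r$, the values of $\h_{r+1}$ are independent and uniform among those allowed. Since the tiling is uniform, the same is true of $\h_{r-1}$.

\subsection{A wave equation}
Let
\[
\square\Psi(v,r)=\Psi(v,r+1)+\Psi(v,r-1)-\tfrac12\sum_{v'\sim v}\Psi(v',r),
\]
and let $c$ be the solution of $\square c=0$ with $c(\cdot,0)=0$ and $c(\cdot,1)=\delta_0$.

\begin{prop}\label{prop:var}
If $\square\Psi=0$, then
\[
\Var\Bigl(\sum_v\Psi(v,t-1)\bar\h_t(v)-\sum_v\Psi(v,t)\bar\h_{t-1}(v)\Bigr)
=4\sum_{r=1}^{t-1}\sum_v\Psi(v,r)^2c(v,r).
\]
\end{prop}
\begin{proof}
Let $v$ be a site at time $r-1$, and let $m$ be the average of $\h_r$ over its four neighbours. In the tiling $(\h_{r-1},\h_r)$ the point $v$ lies on $0$, $1$ or $2$ midlines. In the first case $\h_{r-1}(v)=m$ and $\h_{r+1}(v)=m\pm2$. In the second case both values are determined by $\h_r$ and their sum is $2m$. In the third case $\h_{r-1}(v)=m\pm2$ and $\h_{r+1}(v)=m$. Hence
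\[
\square\bar\h(v,r)=\xi^+(v,r)+\xi^-(v,r),\qquad
\xi^\pm(v,r)=\h_{r\pm1}(v)-\E[\h_{r\pm1}(v)\mid\h_r].
\]
Call the statistic in the proposition $Y$. Summation by parts gives
\[
Y-\sum_{v,\,r<t}\Psi\xi^-=\sum_{v,\,r<t}\Psi\xi^+ .
\]
The $\xi^+$ are martingale differences. The $\xi^-$ are reverse martingale differences, so they are orthogonal to each other and to $Y$. Therefore $\Var Y=4\sum\Psi^2\tilde c$, where $\tilde c(v,r)$ is the probability of the first case minus that of the third.

It remains to see that $\tilde c=c$, which is known \cite{CEP}. For a unit vector $d$, let $p_d(v,r)$ be the probability that $\{v-d,v\}$ is a midline of $(\h_{r-1},\h_r)$. At sites of time $r-1$ we have $\tilde c+\sum_dp_d=1$ and $p_d(v+d,r+1)=p_d(v,r)+\tilde c(v,r)/2$. Thus $C=\sum\tilde c(v,r)x^vz^r$ satisfies
\[
C\,\Bigl(1+\frac12\sum_d\frac{zx^d}{1-zx^d}\Bigr)=\frac{z(1-z^2)}{\prod_d(1-zx^d)} .
\]
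This gives $C=z/(1+z^2-\frac z2\sum_dx^d)$, the generating function of $c$.
\end{proof}

Since $\sum_vc(v,r)=r$, the choice $\Psi=r-t$ gives $\Var\sum_v\h_t(v)=O(t^4)$. The heights are increasing functions of the coins, so their covariances are non-negative by the Harris inequality. It follows that
\begin{equation}\label{eq:apriori}
\Var\Phi_t(g)\le C\sup_{|x_1|+|x_2|\le1}g(x)^2 .
\end{equation}

\subsection{The increments}
Functions of the form $g(x)=\gamma(\sqrt2\,\theta\cdot x)$, with $\gamma$ a polynomial and $\theta$ a unit vector, span all polynomials. By (\ref{eq:apriori}) it is enough to prove theorem~\ref{thm:aztec} for these. Fix such a $g$ and put
\[
Y_t=t^2\bigl(\Phi_t(g)-\Phi_{t-1}(g)\bigr),\qquad S(x)=\sqrt{1-2x_1^2-2x_2^2}.
\]

\begin{prop}\label{prop:incr}
$\displaystyle\lim_{t\to\infty}t^{-2}\Var Y_t=\frac2\pi\int g(x)^2S(x)\,dx$, the integral being over the arctic disc.
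\end{prop}
\begin{proof}
Apply proposition~\ref{prop:var} with $\Psi(v,t-1)=g(v/t)$ and $\Psi(v,t)=(\frac t{t-1})^2g(\frac v{t-1})$. Then $\Psi$ is a polynomial in $v$ of bounded degree. With $y=\sqrt2\,\theta\cdot x$, the coefficients of $\Psi(tx,\lfloor tr\rfloor)$ converge uniformly in $r\in[0,1]$ to those of the solution $\psi(y,r)$ of
\[
\psi_{rr}=\psi_{yy},\qquad\psi(y,1)=\gamma,\qquad\psi_r(y,1)=2\gamma+y\gamma' .
\]
The Fourier transform of $c(\cdot,r)$ is $\sin r\vartheta/\sin\vartheta$, where $2\cos\vartheta=\cos k_1+\cos k_2$. Hence the moments of $t^{-1}c(\cdot,\lfloor tr\rfloor)$ converge to those of a measure whose $y$-marginal is $\frac12\one_{|y|<r}\,dy$. So the limit equals $2\iint_{|y|<r<1}\psi^2$.

If $\Gamma'=\gamma$, then $\psi=A(y+r-1)+B(y-r+1)$ with $2A=((1+y)\Gamma)'$ and $2B=((1-y)\Gamma)'$. Integrating in the characteristic coordinates,
\begin{align*}
2\iint\psi^2&=\int_{-1}^1\bigl[(1-y)A^2+(1+y)B^2+(1+y)\Gamma B\bigr]dy\\
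&=\frac14\int_{-1}^1\bigl[2(1-y^2)\gamma^2+((1-y^2)\Gamma^2)'\bigr]dy=\frac12\int_{-1}^1(1-y^2)\gamma^2\,dy .
\end{align*}
The integral in the proposition has the same value, as one sees by integrating first in the direction orthogonal to $\theta$.
\end{proof}

\subsection{Local statistics}
There are four types $e$ of dominoes, two horizontal and two vertical. For $x$ in the arctic disc define $\theta_e\in(0,\pi)$ by $\cot\theta_e=(1\mp2x_2)/S(x)$ for the horizontal types and $\cot\theta_e=(1\mp2x_1)/S(x)$ for the vertical ones. The following is known, see \cite{CEP,CKP,CJY}.

\begin{prop}\label{prop:local}
If $v/t\to x$, the tiling seen from $v$ converges to the translation invariant dimer measure $\mu_x$ with weights $\sin\theta_e$, in which a domino of type $e$ has probability $\theta_e/\pi$. Conditionally on the heights outside a finite set, $\mu_x$ is uniform.
\end{prop}

Let $W$ be the number of horizontal minus the number of vertical dominoes meeting the square $[0,R]^2$, where $R$ is even. Let $\mathcal O$ be the $\sigma$-field of the tiling outside this square, including the dominoes that cross its boundary.

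\begin{lemma}\label{lem:box}
Under $\mu_x$ we have $\liminf_{R\to\infty}R^{-2}\,\E\Var(W\mid\mathcal O)\ge2S(x)/\pi$.
\end{lemma}

The constant is the same as in proposition~\ref{prop:incr}. So all of the variance of $Y_t$ is created locally, and this is what makes the increments cancel over time.

\begin{proof}[Proof of theorem \ref{thm:aztec}]
Consider the squares $b$ of the grid $R\Z^2$ that lie inside the diamond. Let $\mathcal S$ be generated by the values of $(\h_{t-1},\h_t)$ at the points not interior to any of them. Given $\mathcal S$, the squares are independent and uniformly tiled. The tilings of one square are connected by changes of a single height.

Raising a height by $4$ changes $Y_t$ by $4g(v/t)$ at a site of time $t$, and by $-4g(v/t)+O(1/t)$ at a site of time $t-1$. It changes $W$ by $4$ in one case and by $-4$ in the other. Hence, as a function of the tiling of a square near $tx$, the variable $Y_t$ equals $\pm g(x)W$ plus a constant, up to $O_R(1/t)$. By proposition~\ref{prop:local}, lemma~\ref{lem:box} and Fatou's lemma,
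\[
\liminf_{R\to\infty}\liminf_{t\to\infty}t^{-2}\,\E\Var(Y_t\mid\mathcal S)\ge\frac2\pi\int g^2S\,dx .
\]
Comparing with proposition~\ref{prop:incr} we get
\begin{equation}\label{eq:coarse}
\limsup_{t\to\infty}t^{-1}\bigl\|\E[Y_t\mid\mathcal S]\bigr\|_2\le\epsilon_R,\qquad\epsilon_R\to0\text{ as }R\to\infty.
\end{equation}

Let $\E_v$ average over the height at $v$, given all other heights. By connectedness, $\sum_{v\in b}(1-\E_v)$, summed over the interior points of $b$, is invertible on the functions of mean zero in $b$. So there are functions $a_b$ of the tiling of $b$, with $|a_b|\le C_R$, such that
\[
Y_t-\E[Y_t\mid\mathcal S]=\sum_b\sum_{v\in b}(a_b-\E_va_b)=Y_t'+Y_t''.
\]
Here $Y_t'$ collects the sites of time $t$ and $Y''_t$ those of time $t-1$. Then $\E[Y'_t\mid\h_{t-1}]=0$ and $\E[Y''_t\mid\h_t]=0$. Different squares give orthogonal contributions, so both norms are at most $C_Rt$.

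Let $s<t\le T$, and put $F_t=\E[\Phi_T\mid\h_t]$ and $F^*_t=\E[\Phi_s\mid\h_t]$. By the Markov property,
\[
\E[\Phi_T(Y'_t+Y''_t)]=\E[(F_t-F_{t-1})Y'_t],\qquad
\E[\Phi_s(Y'_t+Y''_t)]=\E[(F^*_{t-1}-F^*_t)Y''_t].
\]
The sequence $F_t$ is a martingale and $F^*_t$ is a reverse martingale, both bounded in $L^2$ by (\ref{eq:apriori}). Since $\Phi_T-\Phi_s=\sum_{s<t\le T}t^{-2}Y_t$, the Cauchy--Schwarz inequality and (\ref{eq:coarse}) give
\[
\E(\Phi_T-\Phi_s)^2\le C_R\Bigl(\sum_{t>s}t^{-2}\Bigr)^{1/2}+C(\epsilon_R+o(1))\log(T/s).
\]
Let $s\to\infty$ with $T/s$ bounded, and then $R\to\infty$.
\end{proof}

\section{The GUE Minor Process}\label{sec:gue}
\subsection{Notation}
We write $A\prec B$, or $A=O_\prec(B)$, if $\mathbb P[|A|>N^\epsilon B]\le N^{-D}$ for all $\epsilon,D>0$ and large $N$. Only $O(N)$ levels are involved. The mean density of eigenvalues at $\kappa$ is $\rho(\Omega(\kappa))(1+O(1/N))$, where $\rho(\Omega)=N\Imag\Omega/\pi$. We also use the following published facts.
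\begin{enumerate}
\item Rigidity \cite{EYY}: on each level the counting function differs from that of the semicircle law by $O_\prec(1)$, uniformly in $x$.
\item $\Var h(\kappa)=(\frac1{2\pi^2}+o(1))\log N$, see \cite{Gu}.
\item If the Brownian motions on level $n$ are given drift $a_n$, then $X(t)$ has the law of the eigenvalues of the minors of $H(t)+t\,\mathrm{diag}(a_1,a_2,\dots)$, see \cite{FF}.
\end{enumerate}

Fix a time $s$. A particle is an index $w=(m,i)$. Put $\lambda_w=m/N$, $\xi_w=X_w(s)$ and $\Omega_w=\Omega(\xi_w,m,s)$. We say that $w$ is \emph{in the bulk} if $\Omega_w$ lies in a fixed large compact subset of the upper half plane.

Choose a matrix $H$ with the law of $H(s)$ whose minors have the eigenvalues $X(s)$, and which is conditionally independent of everything else given $X(s)$. Let $v_w$ be the unit eigenvector of $H_m$ belonging to $\xi_w$, padded with zeros. A Lipschitz function $F$ of $X(s)$ has matrix gradient $\nabla F=\sum_w\partial_wF\,v_wv_w^*$. For a smooth matrix field $V$, Gaussian integration by parts reads
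\begin{equation}\label{eq:ibp}
\E\Tr(V\nabla F)=\E\Bigl[F\Bigl(\frac Ns\Tr HV-\sum_{a,b}\frac{\partial V_{ab}}{\partial H_{ab}}\Bigr)\Bigr].
\end{equation}

\subsection{The backward characteristic}
For fixed Brownian increments, the map $X(s)\mapsto X(t)$ is a composition of Skorokhod maps. It is non-decreasing and commutes with adding a constant \cite{BKR}, and no level depends on a higher one. So it is Lipschitz, and almost surely
\[
J_{iw}(s)=\frac{\partial X^n_i(t)}{\partial X_w(s)}\ge0,\qquad\sum_wJ_{iw}(s)=1 .
\]
Fix $\kappa=(x,n,t)$ and a smooth bump $k\ge0$ around $x$, of width $O(1/N)$, height $O(N)$ and integral one. Let $g$ be its primitive, and put
\[
\varphi=\sum_ig(X^n_i(t)),\qquad\bar\rho=\E\sum_ik(X^n_i(t))=\rho(\Omega(\kappa))(1+O(1/N)).
\]
We define a probability measure on pairs $(y,w)$ by
\[
\langle A\rangle_s=\frac1{\bar\rho}\,\E\sum_{i,w}k(X^n_i(t))\,J_{iw}(s)\,A(X^n_i(t),w).
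\]
It tells where at time $s$ the height at $\kappa$ comes from. Raising all levels above a given one by $\epsilon$ at time $s$ raises them by at most $\epsilon$ at a later time, and leaves the others unchanged. Therefore
\begin{equation}\label{eq:mono}
\langle\one\{\lambda_w\ge\lambda\}\rangle_s\text{ is non-decreasing in $s$, for every }\lambda.
\end{equation}
Let $\pi_w(s)=\bar\rho^{-1}\E[\partial\varphi/\partial X_w(s)\mid X(s)]$.

\begin{lemma}\label{lem:rep}
$\varphi-\E\varphi=\bar\rho\sum_w\int_0^t\pi_w(s)\,dB_w(s)$.
\end{lemma}

\subsection{Sum rules}
For $w$ on a level $m\le n$, let
\[
b_w=\|(H_n-\xi_w)v_w\|^2,\qquad\chi_w=\E[b_w\mid X(s)]-s(\nu-\lambda_w).
\]
We measure the deviation from the ray through $\kappa$ by
\[
D(s)=\langle(\xi_w-sy/t)^2\rangle_s,\qquad d(s)=\langle\lambda_w\rangle_s-\nu s/t,\qquad A(s)=\int_s^td(r)\,dr .
\]

\begin{prop}\label{prop:sum}
For each $1\le j\le n$ we have $\int_0^t\langle\one\{\lambda_w=j/N\}\rangle_r\,dr=t/n$. Moreover,
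\begin{equation}\label{eq:two}
D(s)=\frac{t-s}N-2A(s)\qquad\text{and}\qquad D(s)=s\,d(s)-\langle\chi_w\rangle_s .
\end{equation}
\end{prop}
\begin{proof}
Let $T_j(s)=\sum_iX^j_i(s)$. Give drift $a$ to the levels $1,\dots,j$. By fact (3), this multiplies the law of $X(s)$ by $\exp(aNT_j(s))$, up to normalisation. Comparing with Girsanov's formula to first order in $a$ shows that $T_j(s)$ is the conditional mean, given $X(s)$, of the sum of the $B_w(s)$ on these levels. So lemma~\ref{lem:rep} gives
\begin{equation}\label{eq:trace}
\Cov(\varphi,T_j(s))=\frac{\bar\rho}N\int_0^s\langle\one\{\lambda_w\le j/N\}\rangle_r\,dr .
\end{equation}
For $s=t$ the left side equals $\bar\rho\,tj/(nN)$, by (\ref{eq:ibp}) and unitary invariance. This proves the first claim, and shows that $A(0)=t/2N$.

Let $F=\E[\varphi\mid X(s)]$, a function of the first $n$ levels. Apply (\ref{eq:ibp}) on $H_n$ with $V=H_n^p$, $p=1,2$. The right side involves only level $n$ at the times $s$ and $t$. It is therefore unchanged if we replace $X^n$ by the eigenvalue process of $H_n(\cdot)$, and applying (\ref{eq:ibp}) once more in that model we obtain
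\[
\bar\rho\,\langle v_w^*H_n^pv_w\rangle_s=\E\Tr\bigl[k(H_n(t))H_n(s)^p\bigr].
\]
Given $H_n(t)$, the mean of $H_n(s)$ is $\frac stH_n(t)$ and the mean of $H_n(s)^2$ is $\frac{s^2}{t^2}H_n(t)^2+\nu s(t-s)/t$. We use $p=2$ as it stands, and $p=1$ with $yk(y)$ in place of $k(y)$. Since $v_w^*H_n^2v_w=\xi_w^2+b_w$, the result is
\begin{equation}\label{eq:D}
D(s)=\nu s(t-s)/t-\langle b_w\rangle_s .
\end{equation}
The second formula in (\ref{eq:two}) follows from this and the definition of $\chi_w$.

We now compute $\langle b_w\rangle_s$ in another way. Formula (\ref{eq:ibp}) with $V=H_n^2$ says that
\[
\bar\rho\,\langle\xi_w^2+b_w\rangle_s=\E\bigl[F\,(\tfrac Ns\Tr H_n^3-2nT_n)\bigr].
\]
The first $n$ levels have density proportional to $\prod_{i<j}(x^n_j-x^n_i)\,e^{-N\sum_i(x^n_i)^2/2s}$ on the cone of interlacing arrays. The vector field $\sum_wx_w^2\partial_w$ is tangent to every face of this cone, so integration by parts gives
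\[
\bar\rho\,\langle\xi_w^2\rangle_s=\E\Bigl[F\Bigl(\tfrac Ns\Tr H_n^3-(n-1)T_n-2\sum_{j\le n}T_j\Bigr)\Bigr].
\]
Subtracting and using (\ref{eq:trace}),
\[
\langle b_w\rangle_s=\int_0^s\Bigl(\nu+\frac1N-2\langle\lambda_w\rangle_r\Bigr)dr=\frac{\nu s(t-s)}t-\frac{t-s}N+2A(s).
\]
With (\ref{eq:D}) this is the first formula in (\ref{eq:two}).
\end{proof}

The quantity $d$ enters the two formulas in (\ref{eq:two}) with opposite signs. This forces $D$ to be small as soon as $\chi$ is.

\begin{lemma}\label{lem:chi}
For $s$ bounded below we have $\chi_w\prec N^{-1/2}$ for all $w$, and $\chi_w\prec N^{-1}$ for $w$ in the bulk.
\end{lemma}

\begin{prop}\label{prop:loc}
For $s\le t$ bounded below and $1/N\le r\le1$, the probability under $\langle\cdot\rangle_s$ that $\Omega_w$ is undefined or $|\Omega_w-\Omega(\kappa)|>r$ is $O_\prec\bigl((t-s+r)/(Nr^2)\bigr)$.
\end{prop}
\begin{proof}
Let $e=N^{-1}+\sup_{s/2\le u\le t}|\langle\chi_w\rangle_u|$. Since $D\ge0$, the second formula in (\ref{eq:two}) gives $A(u)\ge-Ce(t-u)$ for $u\ge s/2$. The first one then gives $D(s)\le Ce(t-s)$.

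To control the level, put $\lambda=\nu u/t$ and
\[
I(u)=\int_0^u\langle(\lambda_w-\lambda)^+\rangle_{u'}\,du'+\int_u^t\langle(\lambda-\lambda_w)^+\rangle_{u'}\,du' .
\]
By the first claim of proposition~\ref{prop:sum},
\[
I(u)=\frac tn\sum_{j\le n}\Bigl(\frac jN-\lambda\Bigr)^+-\frac{\nu(t-u)^2}{2t}-A(u)\le\frac{t-u}N-A(u)\le Ce(t-u).
\]
Suppose that $\pm(\lambda_w-\nu s/t)\ge r$ has probability $q>0$ at time $s$, and take $u=s\pm tr/2\nu\in[s/2,t]$. By (\ref{eq:mono}), at every time between $s$ and $u$ we have $\pm(\lambda_w-\nu u/t)\ge r/2$ with probability at least $q$. Hence $I(u)\ge qtr^2/4\nu$, and $q\le Ce(t-s+r)/r^2$.

Together with Chebyshev's inequality for $D$, this proves the proposition with $e$ in place of $1/N$. By lemma~\ref{lem:chi}, $e\prec N^{-1/2}$. The bound just proved then shows that $w$ is outside the bulk with probability $O_\prec(N^{-1/2})$, at all times bounded below. A second application of lemma~\ref{lem:chi} gives $e\prec N^{-1}$.
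\end{proof}

\subsection{Integration by parts}
In this subsection $(x,n,s)$ is any point, $\nu=n/N$ and $\Omega=\Omega(x,n,s)$. For $\Imag z>0$, let $\omega=\omega(z)$ be the solution of $z=s\omega+\nu/\omega$ with $|\omega|^2>\nu/s$. Let $G(z)=(H_n-z)^{-1}$, padded with zeros. By rigidity,
\begin{equation}\label{eq:local}
\Delta(z):=\Tr G(z)+\frac n{s\omega}\prec\frac1{\Imag z}.
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $w$ be in the bulk and on level $m$. Put $\omega_*=\omega$ if $m\le n$, and $\omega_*=\nu/s\omega$ if $m>n$. For bounded $\Real z$ and $y=\Imag z\ge N^{-1+\epsilon}$,
\[
v_w^*G(z)v_w=\frac{-\omega_*}{s(\omega_*-\Omega_w)(\omega_*-\overline{\Omega_w})}\Bigl(1+O_\prec\bigl((N\min(y,1))^{-1/2}\bigr)\Bigr).
\]
The main term is $O\bigl((y+|m-n|/N)^{-1}\bigr)$.
\end{lemma}

Define the smoothed height
\[
h_\eta=\sum_i\Bigl(\frac12+\frac1\pi\arctan\frac{X^n_i(s)-x}\eta\Bigr)=\frac n2+\frac1\pi\Real\int_\eta^\infty\Tr G(x+iy)\,dy .
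\]
Below, $F$ is a bounded Lipschitz function of $X(s)$. It may also depend on the Brownian increments after time $s$.

\begin{prop}\label{prop:stein}
Let $N^{-1+\epsilon}\le\eta\le1$. There are random variables $K_w$, not depending on $F$, with $|K_w|\le CN^{-1}\log N$ and
\[
\Cov(F,h_\eta)=\E\sum_w\partial_wF\,K_w+O_\prec\Bigl(\frac{\sqrt{\Var F}}{N\eta}\Bigr).
\]
For $w$ in the bulk, $\rho(\Omega_w)K_w=\G(\tilde\omega,\Omega_w)+O_\prec((N\eta)^{-1/2})$. Here $\tilde\omega$ satisfies $|\tilde\omega-\Omega|\le C\eta$, and $|\tilde\omega-\Omega_w|$ is comparable to $\eta+|\Omega-\Omega_w|$.
\end{prop}
\begin{proof}
We may assume $\E F=0$. Take $V=G(z)$ in (\ref{eq:ibp}). Its divergence is $-(\Tr G)^2$ and $\Tr HG=n+z\Tr G$. Inserting (\ref{eq:local}) gives
\[
(s\omega-\nu/\omega)\,\E[F\Delta]=\frac sN\,\E\bigl[\Tr(G\nabla F)-F\Delta^2\bigr].
\]
For $z=x+iy$ we have $|s\omega-\nu/\omega|\ge c(1+y)$. Integration in $y$ gives the formula with
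\[
K_w=\frac s{\pi N}\Real\int_\eta^\infty\frac{v_w^*G(x+iy)v_w}{s\omega-\nu/\omega}\,dy,
\]
and $\|G\|\le1/y$ gives the bound on $K_w$.

For $w$ in the bulk, insert lemma~\ref{lem:overlap} and use $dy=(s\omega-\nu/\omega)\,d\omega/i\omega$. The integral is elementary and gives the stated main term, with $\tilde\omega=\omega(x+i\eta)$ if $m\le n$ and $\tilde\omega=\nu/s\overline{\omega(x+i\eta)}$ if $m>n$. In both cases the circle of radius $\sqrt{\nu/s}$ separates $\tilde\omega$ from $\Omega_w$, and $\tilde\omega$ is at distance of order $\eta$ from it. This gives the last assertion.
\end{proof}

For theorem~\ref{thm:moments} we need this on the scale of single eigenvalues. Fix a small $\epsilon>0$. Call a smooth function $f$ \emph{admissible of order $q$ at $x$} if it vanishes to the left of $x-1/N$, equals a constant $\sigma(f)$ to the right of $x+1/N$, and satisfies $|f^{(j)}|\le C_jN^{q\epsilon+j(1+\epsilon)}$ for all $j\ge0$. Constants in $O(\epsilon)$ may depend on $q$ and on the number of points.

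\begin{lemma}\label{lem:micro}
Let $f$ be admissible at $x$, and let $\Var F\le N^{O(\epsilon)}$. Then
\[
\Cov\Bigl(F,\sum_if(X^n_i(s))\Bigr)=\E\sum_w\partial_wF\,K^f_w+O(N^{-1/20+O(\epsilon)}),
\]
where $|K^f_w|\le N^{-9/10+O(\epsilon)}$. If $w$ is in the bulk and $|\Omega_w-\Omega|$ is bounded below, then
\[
\rho(\Omega_w)K^f_w=\sigma(f)\,\G(\Omega,\Omega_w)+O_\prec(N^{-1/40+O(\epsilon)}).
\]
\end{lemma}

\subsection{The limits}
\begin{proof}[Proof of theorem \ref{thm:moments}]
Let $\kappa_j=(x_j,n_j,t_j)$, let $f_j$ be admissible at $x_j$, and let $Y_j$ be the centred version of $\sum_if_j(X^{n_j}_i(t_j))$. By rigidity, $Y_j\prec N^{O(\epsilon)}$. Write $\G_{jk}=\G(\Omega(\kappa_j),\Omega(\kappa_k))$. We show by induction on $p$, for all orders of admissibility at once, that
\begin{equation}\label{eq:wick}
\E\prod_jY_j=\prod_j\sigma(f_j)\sum_{\text{pairings}}\prod\G_{jk}+O(N^{-1/40+O(\epsilon)}).
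\end{equation}
This is clear for $p=0,1$. Let $t_1$ be the earliest time, and apply lemma~\ref{lem:micro} at $\kappa_1$ with $F=Y_2\cdots Y_p$. We have
\[
\partial_wF=\sum_{j\ge2}\ \prod_{k\ne1,j}Y_k\ \sum_if_j'(X^{n_j}_i(t_j))\,J^{(j)}_{iw}(t_1),
\]
where $J^{(j)}$ refers to the level and time of $\kappa_j$.

The function $|f_j'|$ is at most $N^{O(\epsilon)}$ times a bump. So by proposition~\ref{prop:loc}, the particles $w$ not within $N^{-1/4}$ of $\Omega(\kappa_j)$ contribute $O(N^{1-1/2-9/10+O(\epsilon)})$ to the $j$:th term. For the others we may replace $K^{f_1}_w$ by $\sigma(f_1)\G_{1j}/\rho_j$, where $\rho_j=\rho(\Omega(\kappa_j))$. Since $\sum_wJ^{(j)}_{iw}=1$,
\[
\E\prod_jY_j=\sigma(f_1)\sum_{j\ge2}\G_{1j}\,\E\Bigl[\prod_{k\ne1,j}Y_k\sum_i\rho_j^{-1}f_j'(X^{n_j}_i(t_j))\Bigr]+O(N^{-1/40+O(\epsilon)}).
\]
The last sum has mean $\sigma(f_j)+O(N^{-1+O(\epsilon)})$. Its fluctuation is the statistic of the function $f'_j/\rho_j$, which is admissible of one order higher and has $\sigma=0$. By the induction hypothesis for $p-1$ factors, the fluctuation contributes only an error. The hypothesis for $p-2$ factors now gives (\ref{eq:wick}).

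Finally choose $f_j$ of order $0$, equal to the indicator of $(x_j,\infty)$ outside an interval of length $N^{-1-\epsilon}$. The difference between $h(\kappa_j)$ and $\sum_if_j(X_i^{n_j}(t_j))$ is $O_\prec(1)$, and it vanishes with probability $1-O(N^{-\epsilon})$. The theorem follows on taking $\epsilon$ small in terms of $p$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:exponent}]
Let $a>0$ be small and $\eta=N^{-1+a}$. Let $\varphi$, $\varphi'$ be the bump statistics at $\kappa$, $\kappa'$. They differ from $h(\kappa)$, $h(\kappa')$ by $O(1)$ in $L^2$. Let $h_\eta$ be the smoothed height at $\kappa'$, and put $\Omega'=\Omega(\kappa')$.

Proposition~\ref{prop:stein} with $F=\varphi'$ and with $F=h_\eta$ shows that $\Cov(\varphi',h_\eta)$ and $\Var h_\eta$ both equal $\frac1{2\pi^2}\log\frac1\eta+O(1)$. By fact (2), $\Var(\varphi'-h_\eta)\le Ca\log N$, and therefore
\[
\Cov(h(\kappa),h(\kappa'))=\Cov(\varphi,h_\eta)+O(\sqrt a\log N),\qquad
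\Cov(\varphi,h_\eta)=\bar\rho\,\langle K_w\rangle_s+o(1).
\]
Put $\delta_0=\sqrt{(t-s)/N}$. By proposition~\ref{prop:loc},
\begin{equation}\label{eq:near}
|\Omega_w-\Omega(\kappa)|\le N^a(\delta_0+1/N)
\end{equation}
outside a set of probability $O_\prec(N^{-a})$ under $\langle\cdot\rangle_s$. When (\ref{eq:near}) holds,
\[
\bar\rho K_w=-\frac{1+o(1)}{2\pi^2}\log\bigl(\eta+|\Omega_w-\Omega'|\bigr)+O(1).
\]

It remains to show that $\Omega_w$ is not too close to $\Omega'$. By lemma~\ref{lem:rep} and fact (2),
\[
\int_0^t\E\sum_w\pi_w(s)^2\,ds=N\bar\rho^{-2}\Var\varphi\le CN^{-1}\log N .
\]
Let $E$ be the set of $s$ for which the integrand exceeds $N^{-1+a}/(t-s)$. By Markov's inequality it has the required property with $c=a/2$. Let $s\notin E$ and $r=N^{-a}\delta_0$, and suppose that $r\ge1/N$. By rigidity there are $O_\prec((Nr)^2)$ particles with $|\Omega_w-\Omega'|\le r$. By the Cauchy--Schwarz inequality they have probability
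\[
O_\prec\Bigl(Nr\,\bigl(N^{-1+a}/(t-s)\bigr)^{1/2}\Bigr)=O_\prec(N^{-a/2}).
\]
If instead $r<1/N$, then $\delta_0<\eta$. In either case $\eta+|\Omega_w-\Omega'|=\delta N^{O(a)}$ outside a set of probability $O_\prec(N^{-a/2})$. On that set we use $\bar\rho|K_w|\le C\log N$. Taking $a$ small completes the proof.
\end{proof}

\section{Proof of lemmas}\label{sec:lemmas}

\begin{proof}[Proof of lemma \ref{lem:box}]
Label the white and black unit squares along diagonals, so that $\mathsf w(j,k)$ is adjacent to $\mathsf b(j,k)$, $\mathsf b(j+1,k)$, $\mathsf b(j,k-1)$ and $\mathsf b(j+1,k-1)$. Call these the types $e=1,2,3,4$. The first two point \emph{forward} and the last two \emph{backward}. Types $1$ and $4$ are parallel. With $a_e=\sin\theta_e$, the Kasteleyn operator $K$ is convolution with the symbol
\[
P=A_1+A_2+A_3+A_4=a_1+a_2z+a_3\zeta^{-1}-a_4z\zeta^{-1}.
\]
We recall from \cite{CKP,KOS} that $\mu_x$ is determinantal and that $K^{-1}$ has symbol $1/P$. The polynomial $P$ has two simple zeros on the unit torus. At these zeros $A_1,A_2,A_4,A_3$ are the consecutive sides of a cyclic quadrilateral, subtending the angles $2\theta_e$. At distance $d$, the kernel $K^{-1}$ is a sum of two plane waves with frequencies at the zeros, each multiplied by a smooth function homogeneous of degree $-1$, plus $O(d^{-2})$.

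\emph{A modified statistic.} Let $c_e=\pm S\cot\theta_e$, with the plus sign for $e=1,4$, and put $Q=\sum c_eA_e$. If $u,u'$ are the endpoints of the side $A_e$, measured from the centre of the circle, then $A_e\cot\theta_e=\pm i(u+u')$, with the same sign for all four sides. So $Q$ vanishes at the zeros of $P$. It follows that $Q/P$ is bounded and that the kernel of $QK^{-1}$ is $O(d^{-2})$.

For a function $\phi$ on $[0,1]^2$, let $Z_\phi$ be the sum over the white squares $\mathsf w$ in $[0,R]^2$ of $\phi(\mathsf w/R)c_e$, where $e$ is the type of the domino covering $\mathsf w$. Since $c_1+c_4-c_2-c_3=4$, a change of one height inside the square changes $Z_1$ and $\pm W$ by the same amount. Hence $\Var(W\mid\mathcal O)=\Var(Z_1\mid\mathcal O)$.

With $p_e=\theta_e/\pi$, the summands of $Z_1$ have the continuous spectral density
\[
\mathcal D(q)=\sum_ec_e^2p_e-\int\frac QP(p)\,\frac QP(p+q)\,dp ,
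\]
where $dp$ is normalised Haar measure on the torus. Replace $\theta_e$ by $\theta_e\pm\epsilon S$, with the same signs as before. To first order this multiplies $a_e$ by $1+\epsilon c_e$. Differentiating $p_e=\int A_e/P$, which is allowed because $Q$ vanishes at the zeros of $P$, we find $\mathcal D(0)=\sum_ec_e\,\partial_\epsilon p_e=4S/\pi$. There are $R^2/2$ white squares, so for piecewise smooth $\phi$,
\[
R^{-2}\Var Z_\phi\longrightarrow\frac{2S}\pi\int\phi^2 .
\]
We apply this to $\phi$ and to $1-\phi$, with $\phi$ smooth, supported in the open square and close to $1$ in $L^2$. It then suffices to prove that $\E[Z_\phi\mid\mathcal O]-\E Z_\phi$ is $o(R)$ in $L^2$.

The fourth cumulant of $Z_\phi$ is a sum of traces of products of the matrices $\phi^j(\sum_ec_e^jA_e)K^{-1}$, restricted to the square, with the exponents $j$ adding up to $4$. These matrices have rank $O(R^2)$. Their norm is $O(1)$ for $j=1$ and $O(R)$ otherwise. So $(Z_\phi-\E Z_\phi)/R$ is bounded in $L^4$, and it is enough to prove the bound $o(R)$ in $L^1$.

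\emph{A Cauchy formula.} Given $\mathcal O$, the remaining squares form a region $\Lambda$ with Kasteleyn matrix $K_\Lambda$. Let $U$ be $\mathcal O$-measurable with $|U|\le2$ and $\E U=0$, and put $\mathsf D=\E[UK_\Lambda^{-1}]$. Away from the boundary of the square we have $K\mathsf D=0$ and $\mathsf DK=0$. Moreover $\E[UZ_\phi]=\Tr(\phi Q\mathsf D)$.

Let $\psi$ be a smooth cutoff on scale $R$, supported in the open square and equal to $1$ near the support of $\phi$. Then $\psi\mathsf D\psi=K^{-1}\mathsf D'K^{-1}$, where $\mathsf D'=[K,\psi]\mathsf D[\psi,K]$. Thus
\[
\E[UZ_\phi]=\Tr\bigl(\mathsf D'\cdot K^{-1}\phi\,QK^{-1}\bigr).
\]
The commutators are $O(1/R)$ and are supported at distance of order $R$ from the support of $\phi$. There the entries of $K^{-1}\phi\,QK^{-1}$ are $O(R^2\cdot R^{-1}\cdot R^{-2})$. Therefore
\begin{equation}\label{eq:cauchy}
|\E[UZ_\phi]|\le CR^{-3}\sum_{\mathsf b,\mathsf w}\E|K_\Lambda^{-1}(\mathsf b,\mathsf w)|,
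\end{equation}
the sum being over squares well inside $[0,R]^2$. We must show that this sum is $o(R^4)$.

\emph{Monomers.} Let $M(\mathsf w',\mathsf w)=\sum_{\mathsf b}K(\mathsf w',\mathsf b)K^{-1}_\Lambda(\mathsf b,\mathsf w)$, summed over the two forward neighbours of $\mathsf w'$. The same sum over the backward neighbours is $\delta_{\mathsf w'\mathsf w}-M(\mathsf w',\mathsf w)$. Since $a_1a_4+a_2a_3\neq0$, every entry of $K_\Lambda^{-1}$ is a bounded combination of two such sums. So we may estimate $M$ instead. It is a probability when $\mathsf w'=\mathsf w$. Otherwise, by Cramer's rule, $|M(\mathsf w',\mathsf w)|$ is at most the weight of the defective tilings of $\Lambda$ divided by the weight of its tilings. Here a defective tiling leaves $\mathsf w$ uncovered and covers $\mathsf w'$ twice, once forward and once backward.

Take $j$ modulo $L$. The state of a white diagonal is the set of its squares that are matched forward. On the states with $m$ elements, the transfer matrix $T$ is a multiple of the $m$:th exterior power of the circulant with symbol $(a_1+a_2z)/(a_3-a_4z)$, periodic or antiperiodic according to the parity of $m$. So $T$ is normal and has non-negative entries. Its eigenvalue $\|T\|$ has a non-negative unit eigenvector $\Psi$. This is the Slater determinant of the plane waves on the arc $|a_1+a_2z|>|a_3-a_4z|$, up to $O(1)$ modes. The local statistics of the corresponding measure on the cylinder are given by Riemann sums for $K^{-1}$, so they converge to those of $\mu_x$ as $L\to\infty$.

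Let $\sigma^+_j$ add the element $j$ to a state and let $\sigma^-_j$ remove it, without signs. On the cylinder, summing over the outside configurations shows for $k\ge k'$ that
\[
\E|M(\mathsf w(j',k'),\mathsf w(j,k))|\le\bigl\langle\sigma^+_j\Psi,(T/\|T\|)^{k-k'}\sigma^+_{j'}\Psi\bigr\rangle .
\]
For $k<k'$ the same holds with $\sigma^-$ and with the two squares interchanged. Summing over $|j|,|j'|\le CR$ we get at most $\|\sum_j\sigma_j^\pm\Psi\|^2$.

By the formula of Lieb, Schultz and Mattis \cite{LSM}, the limit as $L\to\infty$ of $|\langle\Psi,\sigma^+_0\sigma^-_d\Psi\rangle|$ is $\frac12|\det(O_{i,j+1})_{0\le i,j<d}|$. Here $O$ is twice the discrete sine kernel minus the identity, an orthogonal matrix on $\Z$. Row $i$ of this block has squared norm at most $1-c/(i+1)$. By Hadamard's inequality the determinant tends to $0$ as $d\to\infty$. Hence $\|\sum_j\sigma_j^\pm\Psi\|^2=o(R^2)$ in the limit $L\to\infty$. There are $O(R^2)$ pairs $k,k'$, so the sum in (\ref{eq:cauchy}) is $o(R^4)$.
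\end{proof}

\begin{proof}[Proof of lemma \ref{lem:rep}]
Here $N$ is fixed. Write $\varphi-\E\varphi=\sum_w\int\zeta_w\,dB_w$. Let $F_r$ be the conditional mean of $\varphi$ given $X(r)$, extended to a Lipschitz function on the whole space. Let $\alpha$ be bounded and measurable with respect to the past at some time before $r$, and let $\beta=B(r)-B(r-\delta)$. For small $\delta$,
\[
\E[\alpha\,\beta_wF_r(X(r))]=\frac1N\int_{r-\delta}^r\E[\alpha\,\zeta_w(u)]\,du .
\]
We have $X(r)=X(r-\delta)+\beta$ unless a reflection occurs during $[r-\delta,r]$, an event whose probability tends to $0$ with $\delta$. On that event the difference is at most a constant times the oscillation of $B$ on the interval. Gaussian integration by parts in $\beta$ therefore shows that the left side is $\frac\delta N\bigl(\E[\alpha\,\partial_wF_r(X(r))]+o(1)\bigr)$. At Lebesgue points of $\zeta$ we conclude that $\zeta_w(r)=\partial_wF_r(X(r))=\bar\rho\,\pi_w(r)$.
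\end{proof}

\begin{proof}[Proof of lemma \ref{lem:overlap}]
Write $v=v_w$, $\xi=\xi_w$, $\lambda=m/N$ and $\vartheta=(N\min(y,1))^{-1/2}$. Removing one dimension from a Hermitian matrix changes the trace of its resolvent by $O(1/y)$. So (\ref{eq:local}) holds for all the compressions below, and their resolvents have squared Hilbert--Schmidt norm $O_\prec(N/y)$ for $y\le1$ and $O(N/y^2)$ for $y\ge1$. The case $m=n$ is an exact identity.

Let $m<n$ and condition on $H_m$. Then $H_nv=\xi v+b$, where $b$ is a Gaussian vector in the last $n-m$ coordinates, and $\|b\|^2=s(\nu-\lambda)+O_\prec(\sqrt{(\nu-\lambda)/N})$. Let $u=b/\|b\|$, and let $G'$ be the resolvent of the compression of $H_n$ to $v^\perp$. By the Schur complement formula,
\[
1/v^*Gv=\xi-z-\|b\|^2\,u^*G'u .
\]
The column of this compression belonging to $u$ is Gaussian and independent of its other entries. A second Schur complement, concentration of quadratic forms and (\ref{eq:local}) give $1/u^*G'u=-z+\nu/\omega+O_\prec(\vartheta)=-s\omega+O_\prec(\vartheta)$. So the main term of $1/v^*Gv$ is
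\[
\xi-z+(\nu-\lambda)/\omega=\xi-s\omega-\lambda/\omega .
\]

Let $m>n$. Write the projection of $v$ to the first $n$ coordinates as $\alpha\hat v$ with $\|\hat v\|=1$. Write $\hat v=\alpha v+\beta u$, where $u\perp v$ is a unit vector and $\alpha^2+\beta^2=1$. Let $G'$ be the resolvent of the compression of $H_m$ to the span of $u$ and $\mathbb C^n\cap v^\perp$. Taking the Schur complement of $\mathbb C^n\cap v^\perp$ in both compressions gives
\[
1/v^*Gv=\xi-z+\frac{\beta^2}{\alpha^2}\cdot\frac1{u^*G'u}.
\]
The vector $v$ is uniform on the sphere, so $\beta^2/\alpha^2=(\lambda-\nu)/\nu+O_\prec(\sqrt{(\lambda-\nu)/N})$. Given $v$ and the spectrum of $H_m$, the law of $G'$ is unitarily invariant. Concentration on the sphere and (\ref{eq:local}) give $u^*G'u=-(1+O_\prec(\vartheta))/s\omega$. So the main term of $1/v^*Gv$ is $\xi-\nu/\omega-s\omega\lambda/\nu$.

In both cases the main term is
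\[
\xi-s\omega_*-\lambda/\omega_*=-s(\omega_*-\Omega_w)(\omega_*-\overline{\Omega_w})/\omega_* .
\]
One of the two factors is at least $\Imag\Omega_w$ in modulus, and the other is at least $\bigl||\omega_*|-\sqrt{\lambda/s}\bigr|$. Hence the modulus of the main term is at least $c(y+|\nu-\lambda|)$. Since $\sqrt{|\nu-\lambda|/N}\le\vartheta(y+|\nu-\lambda|)$, all relative errors are $O_\prec(\vartheta)$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:chi}]
Let $w$ be on level $m$. Then $b_w=\sum_{j=m}^{n-1}|c_j^*v_w|^2$, where $c_j\in\mathbb C^j$ is the column added in passing from $H_j$ to $H_{j+1}$. The terms are independent exponential variables with mean $s/N$. This gives the first bound.

Expand $c_j=\sum_iz^j_iv_{(j,i)}$. The $z^j_i$ are complex Gaussians independent of $H_j$. Their moduli are determined by the eigenvalues on the levels $j$ and $j+1$, and their phases remain independent and uniform given $H_j$ and $X(s)$. Therefore
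\[
\chi_w=\sum_{j=m}^{n-1}\sum_ip^j_i\bigl(|z^j_i|^2-s/N\bigr),\qquad
p^j_i=\E\bigl[\,|v_{(j,i)}^*v_w|^2\bigm|X^1(s),\dots,X^j(s)\bigr].
\]
This is a martingale in $j$, and $\sum_ip^j_i=1$. Let $w$ be in the bulk, and apply lemma~\ref{lem:overlap} on level $j$ at $z=X^j_i(s)+iN^{-1+\epsilon}$. This gives
\[
|v_{(j,i)}^*v_w|^2\le\Imag z\cdot|v_w^*G(z)v_w|\prec N^\epsilon/(1+j-m).
\]
As $\epsilon$ is arbitrary, $\sum_{j,i}(p^j_i)^2\prec1$. Burkholder's inequality gives $\chi_w\prec1/N$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:micro}]
Let $\eta=N^{-19/20}$ and $\tau=N^{-9/10}$. Write $\sum_if(X^n_i(s))=\sigma(f)h_\eta+\Tr f_0(H_n)$, where
\[
|f_0(y)|\le\frac{N^{O(\epsilon)}\eta}{\eta+|y-x|},\qquad|f_0'(y)|\le\frac{N^{1+O(\epsilon)}\eta^2}{\eta^2+(y-x)^2}.
\]
The first term is handled by proposition~\ref{prop:stein}. For the second, let $H^r=e^{-r}H+\sqrt{1-e^{-2r}}\,H'$ with $H'$ an independent copy of $H$, and let $Y_r=\E[\Tr f_0(H^r_n)\mid H]$. Integration by parts for the Ornstein--Uhlenbeck semigroup gives
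\[
\Cov(F,Y_0)=\Cov(F,Y_\tau)+\E\sum_w\partial_wF\,K'_w,\qquad
K'_w=\frac sN\int_0^\tau e^{-r}\,\E[v_w^*f_0'(H^r_n)v_w\mid H]\,dr .
\]

Let $\psi_a$ be the orthonormal Hermite functions on the scale of $H$. The extended Hermite kernel \cite{Jo} gives
\[
\Var Y_\tau=\sum_{a<n\le b}e^{-2(b-a)\tau}\Bigl(\int f_0\psi_a\psi_b\Bigr)^2 .
\]
The terms with $b-a\ge cn$ are negligible. For the others $\psi_a$ and $\psi_b$ are bounded near $x$, so the integral is at most $N^{O(\epsilon)}\eta$. Hence $\Var Y_\tau\le N^{O(\epsilon)}\eta^2/\tau^2$, which gives the error term of the lemma.

Clearly $|K'_w|\le\tau N^{O(\epsilon)}$. Now let $w$ be in the bulk with $|\Omega_w-\Omega|$ bounded below, and put $\eta_1=N^{-1/4}$ and $z=x+i\eta_1$. For $r\le\tau$ we have $\|H^r_n-H_n\|\prec\sqrt\tau\ll\eta_1$. By the bound on $f_0'$, the resolvent identity and lemma~\ref{lem:overlap},
\[
|v_w^*f_0'(H^r_n)v_w|\prec N^{1+O(\epsilon)}\eta_1^2\,\|G(z)v_w\|^2=N^{1+O(\epsilon)}\eta_1\Imag v_w^*G(z)v_w\prec N^{1+O(\epsilon)}\eta_1 .
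\]
So $NK'_w\prec N^{-3/20+O(\epsilon)}$ for these $w$. The lemma follows with $K^f_w=\sigma(f)K_w+K'_w$.
\end{proof}

\end{document}
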